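\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Def}[thm]{Definition}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\W}{\mathcal{W}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}
\title[Amenable tensor categories and the Razak-Jacelon algebra]{Actions of amenable tensor categories and quantum groups on the Razak-Jacelon algebra}
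\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\W$ be the Razak-Jacelon algebra. We show that strongly outer actions of an amenable unitary tensor category on a separable nuclear C$^*$-algebra are classified, after tensoring with $\W$, by the induced action on traces. The category may have infinitely many simple objects, and the algebra may have arbitrary ideals and traces. As applications, we obtain a C$^*$-analogue of Popa's classification of amenable subfactors, and we extend Nawata's Rohlin type theorem from finite groups to coamenable compact quantum groups of Kac type.
\end{abstract}
\maketitle

\section{Introduction}

Tensoring with the Cuntz algebra $\cO_2$ erases all differences between simple separable unital nuclear C$^*$-algebras \cite{KP}. The same happens to their symmetries. Izumi \cite{I1} proved that an outer action of a finite group on such an algebra acquires the Rohlin property after tensoring with $\id_{\cO_2}$, and so becomes unique up to conjugacy. Szab\'o \cite{Sz} proved the corresponding uniqueness theorem for amenable groups.

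In the presence of a trace, the Razak-Jacelon algebra $\W$ \cite{J} takes the place of $\cO_2$. Call a C$^*$-algebra \textit{monotracial} if it has a unique tracial state and no unbounded densely defined lower semicontinuous traces. By \cite{EGLN} and \cite{CE}, $A\ot\W\cong\W$ for every simple separable nuclear monotracial $A$. Nawata \cite{Na1} proved that if $\alpha$ is a strongly outer action of a finite group on such an algebra, then $\alpha\ot\id_\W$ has the Rohlin property and is unique up to conjugacy. In \cite{Na2} he obtained uniqueness up to cocycle conjugacy for countable amenable groups. For group actions on unital classifiable algebras, see the recent preprint \cite{X}.

For the AFD II$_1$ factor, the theory goes well beyond groups. Popa \cite{Po} classified amenable subfactors, Masuda and Tomatsu \cite{MT} proved the uniqueness of minimal actions of coamenable compact quantum groups of Kac type, and Tomatsu \cite{To} classified centrally free actions of amenable tensor categories. For C$^*$-algebras with traces, the classification results for quantum symmetries in \cite{BSV}, \cite{CHJ} and \cite{GS} assume either the Rohlin property or an inductive limit structure. We shall assume only outerness conditions.

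Our first theorem extends the main results of \cite{Na1}. We call an action on a monotracial C$^*$-algebra \textit{strongly minimal} if its extension to the tracial von Neumann algebra is minimal. For a finite group this is the same as being strongly outer.

\begin{thmA} (Theorem \ref{thm:rohlin}) \ \\
Let $G$ be a coamenable compact quantum group of Kac type with $C(G)$ separable, and let $\alpha$ be a strongly minimal action of $G$ on a simple separable nuclear monotracial C$^*$-algebra $A$. Then $\alpha\ot\id_\W$ has the Rohlin property if and only if $A^\alpha$ is simple and monotracial. This condition is automatic if $G$ is finite. Actions satisfying it exist for every $G$, and any two of them become conjugate after tensoring with $\id_\W$.
\end{thmA}

It comes from a classification in which neither simplicity nor uniqueness of the trace is needed. Let $T(A)$ be the topological cone of all lower semicontinuous $[0,\infty]$-valued traces on $A$ \cite{ERS}.

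\begin{thmB} (Theorem \ref{thm:main} and Corollary \ref{cor:main}) \ \\
Let $\bA$ and $\bB$ be strongly outer actions of an amenable unitary tensor category on separable nuclear C$^*$-algebras $A$ and $B$. If an isomorphism $\theta:A\to B$ intertwines the induced actions on $T(A)$ and $T(B)$, then $\theta\ot\id_\W$ is approximately unitarily equivalent to a cocycle conjugacy. Consequently, $\bA\ot\W\ot\K$ and $\bB\ot\W\ot\K$ are cocycle conjugate if and only if $T(A)$ and $T(B)$ are equivariantly isomorphic.
\end{thmB}

The last sentence uses the classification of the underlying algebras. For non-simple algebras this is the main result of the preprint \cite{OA}, which we use nowhere else. We also prove a version of Theorem B for exact C$^*$-algebras (Theorem \ref{thm:exact}) and a classification of finite index inclusions with amenable standard invariant (Corollary \ref{cor:inclusion}).

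The proofs rest on an averaging property, which we call the mean Rohlin property. It produces isometries like those in the work of Gabe and Szab\'o \cite{GaS}, and we make them equivariant by summing over F\o lner sets of simple objects. Their real parts are semicircular. Hence the rectangular matrix argument of Haagerup and Thorbj\o rnsen \cite{HT1}, \cite{HT2} compares the two projections in Connes' $2\times2$ matrix trick up to a small error, which $\W$ absorbs. Existence is deduced from uniqueness by gluing two cones, an idea taken from \cite{TWW}.

Section \ref{sec:pre} fixes notation, and Section \ref{sec:comparison} contains the comparison theorem. Uniqueness and existence of equivariant morphisms are proved in Sections \ref{sec:unique} and \ref{sec:exist}. Section \ref{sec:outer} treats nuclear algebras and proves Theorem B. Theorem A is proved in Section \ref{sec:rohlin}.

\section{Preliminaries}\label{sec:pre}

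Tensor products are minimal, $\K=K(\ell^2)$, and $\cQ$ is the universal UHF algebra. For a Banach space $E$, put $E_\infty=\ell^\infty(\mathbb N,E)/c_0(\mathbb N,E)$; it contains $E$ as the constant sequences. For a vector in a Hilbert module we write $|\xi|^2=\ip{\xi,\xi}$.

\subsection{Tensor categories}
Our reference is \cite{NT}. Throughout, $\cC$ is a strict rigid C$^*$-tensor category with simple unit $\one$, direct sums and subobjects. We fix a set $I\ni\one$ of representatives of the simple objects, and assume that it is countable. We write $XY$ for $X\ot Y$, $d$ for the dimension and $\Tr$ for the categorical trace. For $X\in I$, fix a conjugate $\bar X\in I$ and a standard solution $R_X:\one\to\bar XX$, $\bar R_X:\one\to X\bar X$ of the conjugate equations. If $Y$ is simple, then $\cC(Y,X)$ is a Hilbert space with inner product $v^*v'$, and a sum over $v\in\cC(Y,X)$ means a sum over an orthonormal basis. Put $N_{UY}^X=\dim\cC(X,UY)$.

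For $F\subset I$, let $|F|=\sum_{X\in F}d(X)^2$, and let $UF$ be the set of $X\in I$ with $N_{UY}^X\ne0$ for some $Y\in F$. The category is \textit{amenable} if for every object $U$ and $\eps>0$ there is a finite set $F\subset I$ with $|UF\setminus F|<\eps|F|$. By \cite{HI}, this F\o lner condition is equivalent to the usual definition.

\subsection{Actions}
A \textit{$\cC$-algebra} $\bD$ consists of a C$^*$-algebra $D$, a $*$-functor $X\mapsto D(X)$ into the non-degenerate $D$-$D$-correspondences with $D(\one)=D$, and natural associative products $D(X)\times D(Y)\to D(XY)$ which extend the module operations and satisfy
$$\ip{\xi\eta,\xi'\eta'}=\ip{\eta,\ip{\xi,\xi'}\eta'}.$$
It is an \textit{action} of $\cC$ on $D$ if $D$ is separable and the products span a dense subspace of each $D(XY)$. For a C$^*$-algebra $E$, the $\cC$-algebras $\bD\ot E$ and $\bD_\infty$ are defined componentwise.

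A \textit{morphism} $\varphi:\bA\to\bD$ is a natural family of linear maps $A(X)\to D(X)$ preserving products and inner products. An isomorphism between actions is called a \textit{cocycle conjugacy} (see \cite{GN}). An action of a discrete group $\Gamma$ gives the spaces $A(g)=Au_g\subset A\rtimes\Gamma$, and then cocycle conjugacy has its usual meaning. For the trivial category, morphisms are just homomorphisms.

\begin{lem}\label{lem:basic}
Let $\bA$ be an action, $\varphi:\bA\to\bD$ a morphism and $X\in I$. \ \\
(i) $\varphi(A)D(XY)$ lies in the closed span of $\varphi(A(X))D(Y)$. \ \\
(ii) $A$ acts on $A(X)$ by compact operators. For $\xi\in A(X)$ there is $\xi^\sharp\in A(\bar X)$ such that
$$\ip{\varphi(\xi)\eta,\mu}=\ip{\eta,(R_X^*\ot1)(\varphi(\xi^\sharp)\mu)}\qquad(\eta\in D(Y),\ \mu\in D(XY)).$$
(iii) The set of $x\in D$ commuting with the range of $\varphi$ is a C$^*$-algebra.
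\end{lem}
\begin{proof}
Approximate $\bar R_Xa$ by $\sum\xi_k\eta_k$ with $\xi_k\in A(X)$ and $\eta_k\in A(\bar X)$. By the conjugate equations, $\varphi(a)\mu$ is approximated by $\sum\varphi(\xi_k)(R_X^*\ot1)(\varphi(\eta_k)\mu)$, uniformly for $\|\mu\|\le1$. This gives (i). For $\varphi=\id$ it gives the compactness, and it shows that $(a^*\xi)^\sharp=\lim\sum\ip{\xi,\xi_k}\eta_k$ satisfies $\ip{a^*\xi,\xi'}=R_X^*((a^*\xi)^\sharp\xi')$. Every vector has the form $a^*\xi$. So the formula in (ii) holds for $\mu=\varphi(\xi')\mu'$, and then for all $\mu$ by (i).

If $x$ commutes with the range of $\varphi$, then $x^*\varphi(\xi)-\varphi(\xi)x^*$ lies in $\varphi(A)D(X)$ and is orthogonal to $\varphi(A(X))$. It vanishes by (i).
\end{proof}

By Kasparov's stabilization theorem, the left action on $A(X)$ gives a homomorphism $\alpha_X:A\to A\ot\K$. For an action $\bB$ we write $\beta_X$. The \textit{induced action on traces} is $X\cdot\tau=(\tau\ot\Tr)\circ\alpha_X$.

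\subsection{Comparison of morphisms}
Let $\bA$ be an action and $\varphi,\psi:\bA\to\bD$ morphisms. We write $\varphi\precsim\psi$ if there is a contraction $x\in D_\infty$ such that
$$x\varphi(\xi)=\psi(\xi)x,\qquad x^*x\varphi(a)=\varphi(a)$$
for all vectors $\xi$ of $\bA$ and all $a\in A$. We write $\varphi\sim\psi$ if $x$ can be chosen with $xx^*\psi(a)=\psi(a)$ as well. This is Gabe's approximate Murray-von Neumann equivalence \cite{Ga}; see also \cite{GS}. We identify $\bD$ with a corner of $\bD\ot\K$, and $k\varphi$ denotes the direct sum of $k$ copies of $\varphi$. Both relations are transitive, and are preserved by direct sums, compositions and tensoring with homomorphisms. If $\bD=\bB_\infty$, a diagonal argument allows us to take $x\in B_\infty$.

Let $F(\varphi)$ be the commutant of the range of $\varphi$ in $D_\infty$, divided by the annihilator of $\varphi(A)$. If $(e_m)$ is an approximate unit for $A$, then $(\varphi(e_m))_m$ represents the unit of $F(\varphi)$. In $F(\varphi\oplus\psi)$ we have the two projections $p=[(\varphi(e_m)\oplus0)_m]$ and $q=1-p$, and $k\varphi\precsim m\psi$ if and only if $k[p]\le m[q]$ in the Murray-von Neumann semigroup.

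\subsection{Razak-Jacelon algebra}
We use the following facts.
\begin{itemize}
\item $\W$ has stable rank one, and $E\ot\W\cong\W$ for every simple separable nuclear monotracial $E$ (\cite{EGLN}, \cite{CE}).
\item Homomorphisms $\W\to\W\ot\K$ which agree on the trace are approximately unitarily equivalent (\cite{Raz}, \cite{Rob}).
\item There is a continuous action $\gamma$ of the multiplicative group $(0,\infty)$ on $\W\ot\K$ such that $\gamma_t$ multiplies the trace by $t$. It is the dual flow on $\cO_2\rtimes\mathbb R\cong\W\ot\K$ (\cite{KK}, \cite{Rob}).
\end{itemize}
Put $\iota_t=\gamma_t|_{\W}:\W\to\W\ot\K$. Then $\iota_1=\id_\W$, $\iota_s\oplus\iota_t\sim\iota_{s+t}$, and
\begin{equation}\label{eq:cont}
\|\iota_s(w)-\iota_t(w)\|\to0\quad\text{as }s/t\to1\qquad(w\in\W).
\end{equation}
For $\varphi:\bA\to\bB_\infty$, we regard $\varphi\ot\id_\W$ as a morphism into $(\bB\ot\W)_\infty$. Since $\W\ot\W\cong\W$, several tensor factors $\id_\W$ can always be merged into one.

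\begin{lem}\label{lem:unitary}
If $\varphi,\psi:\bA\to(\bB\ot\W)_\infty$ and $\varphi\sim\psi$, then $\psi=\mathrm{Ad}((u_n)_n)\circ\varphi$ for some unitaries $u_n\in(B\ot\W)^\sim$.
\end{lem}
\begin{proof}
It suffices to show that every $x\in B\ot\W$ is a limit of invertible elements of $(B\ot\W)^\sim$. Indeed, an element implementing $\varphi\sim\psi$ can then be written as $u|x|$ with $u=(u_n)_n$, and $u$ has the required property. In particular the lemma holds for homomorphisms into $\W_\infty$.

Choose isomorphisms $\kappa_n:M_{n+1}(\W)\to\W$. By \eqref{eq:cont} and the case just settled, we can conjugate them so that $\kappa_n(w\ot(1_n\oplus0))\to w$ for all $w$. Then $x=\lim(\id\ot\kappa_n)(x\ot(1_n\oplus0))$. If $x=x_1x_2$ and $s\in M_{n+1}$ is the shift, then $x\ot(1_n\oplus0)=(x_1\ot s^*)(x_2\ot s)$. As in \cite{Ror}, this product of two nilpotent elements is a limit of invertible elements.
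\end{proof}

\section{Comparison theorem}\label{sec:comparison}

In this section $\bA$ is an action. We first show that $\W$ absorbs small errors in multiplicity.

\begin{pro}\label{pro:absorb}
Let $\varphi,\psi:\bA\to\bD$ satisfy $k\varphi\precsim(k+1)\psi$ and $k\psi\precsim(k+1)\varphi$ for all $k$. Then $\varphi\ot\id_\W\sim\psi\ot\id_\W$.
\end{pro}
\begin{proof}
Put $F=F(\varphi\oplus\psi)$ and fix $k$. Choose projections $r,r'$ over $F$ with $k[p]+[r]=(k+1)[q]$ and $(k+1)[q]+[r']=(k+2)[p]$. Then $k[p]+[r]+[r']=(k+2)[p]$. Using this $k$ times, we get $k[p]+k[r]+k[r']=3k[p]$. Hence there is a projection $r''$ with
$$3k[p]=k[r]+[r''],\qquad (3k+3)[q]=(k+3)[r]+[r''].$$
For homomorphisms from $\W$ into $F\ot\W\ot\K$, this gives
$$p\ot\iota_1\sim(r\ot\iota_{\frac13})\oplus(r''\ot\iota_{\frac1{3k}}),\qquad
q\ot\iota_1\sim(r\ot\iota_{\frac{k+3}{3k+3}})\oplus(r''\ot\iota_{\frac1{3k+3}}).$$
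By \eqref{eq:cont}, the difference of the right hand sides tends to zero pointwise as $k\to\infty$. Thus $p\ot\id_\W\sim q\ot\id_\W$.

Let $F_0$ be the commutant of which $F$ is a quotient. Lift the contractions implementing this equivalence to $F_0\ot\W$, and map them into $M_2(D\ot\W)_\infty$. For $y\in F_0\ot\W$, the norm of $y((\varphi\oplus\psi)(\xi)\ot1)$ is at most $\|\xi\|$ times the norm of the image of $y$ in $F\ot\W$. Therefore the lifts implement $\varphi\ot\id_\W\sim\psi\ot\id_\W$.
\end{proof}

Let $\cO\cong\cO_\infty$ be generated by isometries $\ell_{ij}$ $(i,j\in\mathbb N)$ with mutually orthogonal ranges. Let $\cS\subset\cO$ be the unital subalgebra generated by the free semicircular system $\ell_{ij}+\ell_{ij}^*$. By the strong convergence theorem \cite[Theorem A]{HT2}, $\cS$ embeds unitally into $\prod M_n/\bigoplus M_n$, and hence into $\cQ_\infty$. For $\varphi,\psi:\bA\to\bB_\infty$, let $F_\cS\subset F_\cO$ be the algebras $F(\varphi\oplus\psi)$ computed in $(\bB\ot\cS)_\infty$ and $(\bB\ot\cO)_\infty$, respectively.

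\begin{thm}\label{thm:comparison}
Let $B$ be exact, $\varphi,\psi:\bA\to\bB_\infty$ and $a,b>0$. Suppose that $v_j,w_j\in qF_\cO p$ $(j\in\mathbb N)$ satisfy
$$v_j+w_j\in F_\cS,\qquad v_j^*v_k=\delta_{jk}\,ap,\qquad w_jw_k^*=\delta_{jk}\,bq.$$
Then $\varphi\ot\iota_{a/b}\sim\psi\ot\iota_1$. In particular, $\varphi\ot\id_\W\sim\psi\ot\id_\W$ if there are isometries $V_j\in F_\cO$ $(j\in\mathbb N)$ with mutually orthogonal ranges such that $V_jp=qV_j$ and $V_j+V_j^*\in F_\cS$.
\end{thm}
\begin{proof}
Arrange $mk$ of the $v_j$ in an $m\times k$ matrix $v$, and the corresponding $w_j$ in a matrix $w$. Then $v^*v=ma(p\ot1_k)$ and $ww^*=kb(q\ot1_m)$, and $c=v+w$ has entries in $qF_\cS p$. If $k/m<a/b$, then
$$c^*c\ge(\sqrt{ma}-\sqrt{kb})^2(p\ot1_k).$$
So $k[p]\le m[q]$ in $F_\cS$; that is, $k\varphi\precsim m\psi$ in $(\bB\ot\cS)_\infty$.

Since $B$ is exact, there is a canonical homomorphism $B\ot\cQ_\infty\to(B\ot\cQ)_\infty$. Thus we have a morphism $\bB\ot\cS\to(\bB\ot\cQ)_\infty$ which is the identity on $\bB$. Apply it to each term of a sequence implementing $k\varphi\precsim m\psi$, and choose a sufficiently late coordinate each time. This shows that $k\varphi\precsim m\psi$ in $(\bB\ot\cQ)_\infty$. The restriction of an isomorphism $\cQ\ot\W\to\W$ to $1\ot\W$ is equivalent to $\id_\W$. Hence $\varphi\ot\iota_k\precsim\psi\ot\iota_m$.

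Rescaling by $\gamma$, we get $\varphi\ot\iota_s\precsim\psi\ot\iota_t$ whenever $s/t<a/b$. The same argument with $cc^*$ gives the reverse relation whenever $s/t>a/b$. So Proposition \ref{pro:absorb} applies to $\varphi\ot\iota_{a/b}$ and $\psi\ot\iota_1$. Under $\W\ot\W\cong\W$, the homomorphism $\iota_t\ot\id_\W$ is equivalent to $\iota_t$, and the first assertion follows. For the second, take $v_j=V_jp$ and $w_j=V_j^*p$.
\end{proof}

\section{Uniqueness theorem}\label{sec:unique}

Let $\bB$ be an action. For $Z\in I$ and $\eta\in B(Z)$, put $E(\eta)=\eta$ if $Z=\one$, and $E(\eta)=0$ otherwise. A finite family $f=(f_i)$ of self-adjoint elements with $\sum f_i^2\le1$ is called \textit{admissible}. We write $f[\eta]=\sum f_i\eta f_i$.

\begin{Def}
The action $\bB$ has the \textit{mean Rohlin property} if there is a net of admissible families $f$ in $B$ such that $\|f[\eta]-E(\eta)\|\to0$ for all $Z\in I$ and $\eta\in B(Z)$.
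\end{Def}

Tensoring $f$ with an approximate unit shows that the property passes to the tensor product of $\bB$ with any separable C$^*$-algebra.

\begin{lem}\label{lem:L}
Let $\bB$ have the mean Rohlin property, let $D\subset B_\infty$ be a separable C$^*$-subalgebra, and let $T_Z\subset B(Z)_\infty$ $(Z\in I\setminus\{\one\})$ be separable sets. Then there are contractions $L_j\in(B\ot\cO)_\infty\cap D'$ $(j\in\mathbb N)$ such that
$$L_j+L_j^*\in(B\ot\cS)_\infty,\qquad L_j^*L_kx=\delta_{jk}x\quad(x\in D),\qquad L_j^*T_ZL_k=0.$$
\end{lem}
\begin{proof}
Choose admissible families $f^{(n)}$ with $f^{(n)}[\eta_n]-E(\eta_n)\to0$ for all $(\eta_n)_n$ in $D$ or in some $T_Z$. Put $L_j=(\sum_if_i^{(n)}\ot\ell_{ij})_n$. Then $L_j^*\eta L_k=\delta_{jk}E(\eta)$ for these $\eta$. For $x\in D$, expanding the square gives $|xL_j-L_jx|^2=x^*(L_j^*L_j-1)x\le0$. So $L_j$ commutes with $D$.
\end{proof}

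Let $\bA$ be an action, $\pi:\bA\to\bD$ a morphism, and $z\in D\cap\pi(A)'$. Define
$$J^z_{X,Y}:A(XY)\to D(XY),\qquad \xi\eta\mapsto\pi(\xi)z\pi(\eta)\quad(\xi\in A(X),\ \eta\in A(Y)).$$
Since $z$ commutes with the positive matrices $(\pi\ip{\xi_k,\xi_l})_{k,l}$, this is a well defined map of norm at most $\|z\|$. It is natural in $X$ and $Y$. On products one checks that
\begin{equation}\label{eq:J}
\pi(\zeta)J^z_{X,Y}(\nu)=J^z_{UX,Y}(\zeta\nu),\qquad J^z_{X,Y}(\nu)\pi(\zeta)=J^z_{X,YU}(\nu\zeta)\quad(\zeta\in A(U)),
\end{equation}
\begin{equation}\label{eq:Jadj}
\ip{J^z_{X,Y}(\nu),\pi(\nu')}=\ip{\pi(\nu),J^{z^*}_{X,Y}(\nu')}.
\end{equation}
The next lemma takes the place of the orthogonality of Rohlin projections.

\begin{lem}\label{lem:orth}
Let $z_j\in D\cap\pi(A)'$ satisfy $z_j^*\pi(\eta)z_k=\delta_{jk}\pi(E(\eta))$ for all $Z\in I$ and $\eta\in A(Z)$. Let $U,X,Y,X',Y'\in I$, $w\in\cC(U,XY)$ and $w'\in\cC(U,X'Y')$. Then the inner product
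$$\ip{w^*J^{z_j}_{X,Y}(\nu),\,w'^*J^{z_k}_{X',Y'}(\nu')}$$
vanishes unless $(j,X,Y)=(k,X',Y')$. In that case it equals
$$\frac{d(U)}{d(X)d(Y)}\,(w'^*w)\,\pi\ip{\nu,\nu'}.$$
\end{lem}
\begin{proof}
We suppress $\pi$, and may assume that $\nu=\xi\eta$ and $\nu'=\xi'\eta'$. By Lemma \ref{lem:basic}(ii), the inner product equals
$$\ip{\eta,(R_X^*\ot1)(1\ot ww'^*)(z_j^*\xi^\sharp\xi'z_k\eta')}.$$
Decompose $\bar XX'$ into simple objects. The projection onto the trivial part is $\delta_{XX'}d(X)^{-1}R_XR_X^*$, so
$$z_j^*\xi^\sharp\xi'z_k=\delta_{jk}\delta_{XX'}d(X)^{-1}R_X\ip{\xi,\xi'}.$$
For $X=X'$, the partial trace $(R_X^*\ot1)(1\ot ww'^*)(R_X\ot1)$ is a morphism $Y'\to Y$. It vanishes if $Y\neq Y'$, and otherwise it is the scalar $\Tr(ww'^*)/d(Y)=d(U)w'^*w/d(Y)$.
\end{proof}

\begin{thm}\label{thm:unique}
Let $\cC$ be amenable, and let $\bA$ and $\bB$ be actions. Assume that $B$ is exact and that $\bB$ has the mean Rohlin property. If $\varphi,\psi:\bA\to\bB_\infty$ satisfy $\varphi|_A\sim\psi|_A$, then $\varphi\ot\id_\W\sim\psi\ot\id_\W$.
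\end{thm}
\begin{proof}
Let $x\in B_\infty$ implement $\varphi|_A\sim\psi|_A$. Take $L_j$ as in Lemma \ref{lem:L} for $x$ and the ranges of $\varphi$ and $\psi$. Put
$$\pi=\varphi\oplus\psi,\qquad z_j=\begin{pmatrix}0&L_jx^*\\L_jx&0\end{pmatrix}.$$
These satisfy the assumptions of Lemma \ref{lem:orth}. For a non-empty finite set $F\subset I$ and a positive contraction $e\in A$, define
$$y_j=|F|^{-1/2}\sum_{X\in F}d(X)\,\bar R_X^*J^{z_j}_{X,\bar X}(\bar R_Xe)\in M_2(B\ot\cO)_\infty.$$
This is an off-diagonal matrix. Lemma \ref{lem:orth} with $U=\one$ gives $y_j^*y_k=\delta_{jk}\pi(e^2)$. By \eqref{eq:J} and \eqref{eq:Jadj}, $y_j^*$ is given by the same formula with $z_j^*$ in place of $z_j$. Hence $y_j+y_j^*\in M_2(B\ot\cS)_\infty$.

We estimate the commutator of $y_j$ with $\pi(\zeta)$, where $U\in I$ and $\zeta\in A(U)$. Write $J=J^{z_j}$, and put
$$\Gamma_{X,Y}(\zeta)=\sum_{w\in\cC(U,X\bar Y)}w^*J_{X,\bar Y}(w\zeta).$$
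When $v$ runs through an orthonormal basis of $\cC(X,UY)$, the morphisms $(v^*\ot1)(1_U\ot\bar R_Y)$ form an orthogonal basis of $\cC(U,X\bar Y)$ with squared norms $d(X)/d(U)$. So \eqref{eq:J} and $1_{UY}=\sum_{X,v}vv^*$ give
$$\pi(\zeta)\bar R_Y^*J_{Y,\bar Y}(\bar R_Ye)=(1\ot\bar R_Y^*)J_{UY,\bar Y}\big((1\ot\bar R_Y)(\zeta e)\big)=\sum_X\frac{d(X)}{d(U)}\Gamma_{X,Y}(\zeta e).$$
In the same way, decomposing $\bar XU$, we obtain
$$\bar R_X^*J_{X,\bar X}(\bar R_Xe)\pi(\zeta)=\sum_Y\frac{d(Y)}{d(U)}\Gamma_{X,Y}(e\zeta).$$
Thus, as $e$ runs through an approximate unit, $y_j\pi(\zeta)-\pi(\zeta)y_j$ converges, uniformly in $j$, to the finite sum
$$|F|^{-1/2}\sum_{X,Y}(1_F(X)-1_F(Y))\frac{d(X)d(Y)}{d(U)}\Gamma_{X,Y}(\zeta).$$
By Lemma \ref{lem:orth}, the square of its norm is at most
$$\frac{\|\zeta\|^2}{|F|}\sum_{X,Y}|1_F(X)-1_F(Y)|\,N_{UY}^X\frac{d(X)d(Y)}{d(U)}\le\|\zeta\|^2\,\frac{|UF\setminus F|+|\bar UF\setminus F|}{|F|}.$$
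Here we used $\sum_YN_{UY}^Xd(Y)=d(U)d(X)$ and $\sum_XN_{UY}^Xd(X)=d(U)d(Y)$.

Now let $F$ run through a F\o lner sequence, and let $e$ run sufficiently fast through an approximate unit. The resulting sequences define isometries $V_j\in F_\cO$ as in the last part of Theorem \ref{thm:comparison}.
\end{proof}

The orthogonality relations also show that $X\bar X$ acts approximately trivially.

\begin{pro}\label{pro:adjoint}
Let $\bB$ be an action with the mean Rohlin property on an exact C$^*$-algebra. Then $\beta_{X\bar X}\ot\iota_t\sim\id_B\ot\iota_{td(X)^2}$ for all $X\in I$ and $t>0$.
\end{pro}
\begin{proof}
Let $\pi:\bB\to(\bB\ot\cO)_\infty$ be the inclusion, and take $L_j$ as in Lemma \ref{lem:L} for its range. For a positive contraction $e\in B$, put
$$v_j(e)=J^{L_j}_{X,\bar X}(\bar R_Xe),\qquad w_j(e)=J^{L_j^*}_{X,\bar X}(\bar R_Xe).$$
We regard these as elements of $(C\ot\cO)_\infty$, where $C$ is the exact algebra $K(B\oplus B(X\bar X))$. Their sum lies in $(C\ot\cS)_\infty$. Since $L_j^*bL_k=\delta_{jk}b$ for $b\in B$, we have $v_j(e)^*v_k(e)=\delta_{jk}d(X)e^2$.

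For $\nu\in B(X\bar X)$, \eqref{eq:Jadj} gives $w_j(e)^*\nu=\bar R_X^*J^{L_j}_{X,\bar X}(e\nu)$. Hence, by Lemma \ref{lem:orth},
$$\ip{\nu,w_j(e)w_k(e)^*\nu'}=\delta_{jk}d(X)^{-1}\ip{\nu,e^2\nu'}.$$
By Lemma \ref{lem:basic}(i), such vectors $\nu$ generate $B\cdot(B(X\bar X)\ot\cO)_\infty$ as a right Hilbert module, and this module contains the $w_j(e)$. So $w_j(e)w_k(e)^*=\delta_{jk}d(X)^{-1}\beta_{X\bar X}(e^2)$.

The maps $v_j(\cdot)$ and $w_j(\cdot)$ are $B$-bimodule maps. Letting $e$ run through an approximate unit, we can apply Theorem \ref{thm:comparison} to the homomorphisms $\id_B$ and $\beta_{X\bar X}$, with $a=d(X)$ and $b=d(X)^{-1}$. This gives the case $t=1$, and $\gamma_t$ gives the others.
\end{proof}

\section{Existence theorem}\label{sec:exist}

Let $\bA$ and $\bB$ be actions. A homomorphism $\theta:A\to B$ is \textit{approximately equivariant} if $(\theta\ot\id_\K)\circ\alpha_X\sim\beta_X\circ\theta$ for each $X\in I$. No compatibility between different objects is required.

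\begin{thm}\label{thm:exist}
Let $\cC$ be amenable. Assume that $B$ is exact and that $\bB$ has the mean Rohlin property. If $\theta:A\to B$ is approximately equivariant, then there is a morphism $\bA\ot\W\to\bB\ot\W$ whose restriction to $A\ot\W$ is approximately unitarily equivalent to $\theta\ot\id_\W$.
\end{thm}
\begin{proof}
\textit{Step 1: induction.} Put $H_X=A(X)\ot_\theta B(\bar X)$ and $H=\bigoplus_{X\in I}H_X$. The left action $\theta_X:A\to K(H_X)$ satisfies $\theta_X\sim\beta_{X\bar X}\circ\theta$. By Proposition \ref{pro:adjoint},
\begin{equation}\label{eq:thetaX}
\theta_X\ot\iota_t\sim\theta\ot\iota_{td(X)^2}.
\end{equation}
We equip $H$ with the regular half-braiding (cf.\ \cite{NY}). For $X,Y\in I$ and $v\in\cC(Y,UX)$, put
$$\tilde v=\Big(\frac{d(X)}{d(Y)}\Big)^{1/2}(1_{\bar YU}\ot\bar R_X^*)(1_{\bar Y}\ot v\ot1_{\bar X})(R_Y\ot1_{\bar X})\in\cC(\bar X,\bar YU).$$
The map $v\mapsto\tilde v$ is unitary by Frobenius reciprocity. Hence the operators
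$$\sum_{v\in\cC(Y,UX)}v^*\ot\tilde v:\ A(UX)\ot_\theta B(\bar X)\to A(Y)\ot_\theta B(\bar YU)$$
are the entries of a unitary bimodule map $c_U:A(U)\ot_AH\to H\ot_BB(U)$, natural in $U$. The conjugate equations give $((1_U\ot v)u)^\sim=(\tilde u\ot1_V)\tilde v$ for $v\in\cC(Y,VX)$ and $u\in\cC(Z,UY)$. Therefore $c_{UV}=(c_U\ot1)(1\ot c_V)$.

For $\zeta\in A(U)$, define $\pi(\zeta):H\to H\ot_BB(U)$ by $\pi(\zeta)\xi=c_U(\zeta\ot\xi)$. Then
$$\pi(\zeta)^*\pi(\zeta')=\pi\ip{\zeta,\zeta'},\qquad\pi(\zeta\zeta')=(\pi(\zeta)\ot1)\pi(\zeta'),$$
and $\pi(\zeta)$ is compact on each $H_X$. Embedding $H$ as a direct summand of $\ell^2\ot B$, we regard $K(H,H\ot_BB(U))$ as a subspace of $B(U)\ot\K$.

\textit{Step 2: a morphism on the cone.} Enumerate $I$. Fix $n$, and let $V$ be the direct sum of $\one$, the first $n$ simple objects and their conjugates. Choose a finite set $F$ with $|V^nF\setminus F|<|F|$. Let $r(X)\in\{0,1,\dots,\infty\}$ be the least $r$ with $X\in V^rF$, and put $m_r=|\{X:r(X)=r\}|$. Define $t_n,\dots,t_1$ successively by
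$$\sum_{j=i}^nt_jm_{j-i}=\frac1n\qquad(1\le i\le n).$$
Since $m_1+\dots+m_n<m_0$, downward induction gives $0<t_j\le1/(nm_0)$.

Let $h_j$ act on $H_X$ as the scalar $\max(j-r(X),0)/n$. Let $U$ be one of the first $n$ simple objects. If $N_{UX}^Y\ne0$, then the scalars for $X$ and $Y$ differ by at most $1/n$, and $d(Y)\ge d(X)/d(U)$. The last inequality shows that each $X$ has at most $d(U)^2$ such neighbours $Y$, and symmetrically for each $Y$. The Schur test gives
$$\|(h_j\ot1)\pi(\zeta)-\pi(\zeta)h_j\|\le d(U)^2\|\zeta\|/n\qquad(\zeta\in A(U)).$$
It follows that the maps
$$\Lambda_n(g\ot\zeta\ot w)=\bigoplus_{j=1}^n\pi(\zeta)g(h_j)\ot\iota_{t_j}(w),$$
which preserve inner products, are asymptotically multiplicative. They define a morphism $C_0(0,1]\ot\bA\ot\W\to(\bB\ot\W\ot\K)_\infty$. By \eqref{eq:thetaX} and the choice of the $t_j$, we have
\begin{equation}\label{eq:levels}
\Lambda_n(g\ot a)=\bigoplus_{i=1}^ng(i/n)\sigma_{n,i}(a)\quad(a\in A\ot\W),\qquad\sigma_{n,i}\sim\theta\ot\iota_{1/n}.
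\end{equation}
Put $\bA'=\bA\ot\W\ot\W$, and let $\Lambda=(\Lambda_n)_n\ot\id_\W$, a morphism on $C_0(0,1]\ot\bA'$.

\textit{Step 3: gluing.} Put $\check g(t)=g(1-t)$. Exchanging $i$ and $n-i$ in \eqref{eq:levels} shows that the restriction of $\Lambda_n$ to $C_0(0,1)\ot A\ot\W$ is equivalent to its composition with $g\mapsto\check g$. By Theorem \ref{thm:unique}, there is a contraction $x$ such that
$$x\Lambda(g\ot\zeta)=\Lambda(\check g\ot\zeta)x$$
for all $g\in C_0(0,1)$ and all vectors $\zeta$ of $\bA'$, and such that $x^*x$ and $xx^*$ act as units on these elements. By Lemma \ref{lem:basic}(iii), $x^*$ satisfies the same relation. Let $t$ be the identity function and $k=(t-t^2)^{1/2}=\check k$. Define
$$\Phi(\zeta)=\begin{pmatrix}\Lambda(t\ot\zeta)&x^*\Lambda(k\ot\zeta)\\x\Lambda(k\ot\zeta)&\Lambda(t\ot\zeta)\end{pmatrix}.$$
The identities $t^2+k^2=t$ and $tk+(1-t)k=k$ show that $\Phi$ preserves products and inner products. So $\Phi$ is a morphism on $\bA'$.

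\textit{Step 4: the restriction of $\Phi$ to $A'$.} For $0\le s<1$, put $\sigma^s=(\bigoplus_{i>sn}\sigma_{n,i})_n\ot\id_\W$. By \eqref{eq:levels} and \eqref{eq:cont}, $\sigma^s\sim\theta\ot\iota_{1-s}\ot\id_\W$. Let $(e_m)$ be an approximate unit for $A'$, and consider the following elements of $F(\sigma^0)$:
$$h=[(\Lambda(t\ot e_m))_m],\qquad v=[(x\Lambda(k\ot e_m))_m],\qquad p_s=[(\sigma^s(e_m))_m].$$
Then $vh=(1-h)v$, and $p_s$ is a projection commuting with $h$ such that $hp_s\ge sp_s$ and $h(1-p_s)\le s$. The homomorphisms $\Phi|_{A'}$ and $2\sigma^s$ are the compressions of $2\sigma^0$ by the projections
$$P=\begin{pmatrix}h&v^*\\v&h\end{pmatrix}\qquad\text{and}\qquad P_s=p_s\oplus p_s.$$

Let $s>1/2$, and take a continuous $g$ equal to $0$ on $[0,1/2]$ and $1$ on $[s,1]$. Then $p_svp_s=p_sg(h)g(1-h)vp_s=0$. So $P_sPP_s\ge P_s/2$, and $P_s$ is subequivalent to $P$. If $s<1/2$, then similarly $(1-p_s)v(1-p_s)=0$. So $\|P(1-P_s)\|^2\le1/2$, and $P$ is subequivalent to $P_s$. Therefore
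$$\theta\ot\iota_s\ot\id_\W\precsim\Phi|_{A'}\precsim\theta\ot\iota_{s'}\ot\id_\W\qquad(s<1<s').$$
By Proposition \ref{pro:absorb}, $\Phi|_{A'}\ot\id_\W\sim\theta\ot\id_{\W\ot\W\ot\W}$. Conjugate $\Phi\ot\id_\W$ by a contraction implementing this equivalence, and merge the copies of $\W$. We obtain a morphism $\Phi'$ on $\bA\ot\W$ which extends $\theta\ot\id_\W$. Its range lies in the corner $(\bB\ot\W)_\infty$, since every vector of $\bA\ot\W$ has the form $a\zeta b$ with $a,b\in A\ot\W$.

\textit{Step 5: reindexing.} We argue as in \cite{Ga} and \cite{GN}. Write $\Phi'\ot\id_\W=(\Psi_n)_n$. All reindexings of $\Phi'$ have the same restriction to $A\ot\W$. So Theorem \ref{thm:unique} and Lemma \ref{lem:unitary} show that $(\Psi_{m_k})_k$ and $(\Psi_{n_k})_k$ are unitarily equivalent whenever $m_k,n_k\to\infty$. Hence, given a finite set and $\eps>0$, all $\Psi_n$ with $n$ large are unitarily equivalent to each other within $\eps$ on this set. We can therefore choose $n_k\to\infty$ and unitaries $u_k$ such that $u_k\Psi_{n_k}(\zeta)u_k^*$ converges for $\zeta$ in a countable dense set. The morphism $(\mathrm{Ad}(u_k)\circ\Psi_{n_k})_k$ then takes values in the constant sequences. Merging the copies of $\W$ completes the proof.
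\end{proof}

\begin{thm}\label{thm:exact}
Let $\cC$ be amenable, and let $\bA$ and $\bB$ be actions with the mean Rohlin property on exact C$^*$-algebras. If $\theta:A\to B$ is an approximately equivariant isomorphism, then there is a cocycle conjugacy $\bA\ot\W\to\bB\ot\W$ whose restriction to $A\ot\W$ is approximately unitarily equivalent to $\theta\ot\id_\W$.
\end{thm}
\begin{proof}
Apply Theorem \ref{thm:exist} to $\theta$ and $\theta^{-1}$, obtaining $\Phi$ and $\Psi$. By Theorem \ref{thm:unique} and Lemma \ref{lem:unitary}, both compositions of $\Phi\ot\id_\W$ and $\Psi\ot\id_\W$ are approximately unitarily equivalent to the identity morphisms. Elliott's two-sided intertwining, in the form given in \cite{GN}, shows that $\Phi\ot\id_\W$ is approximately unitarily equivalent to a cocycle conjugacy.
\end{proof}

\section{Classification of strongly outer actions}\label{sec:outer}

Let $\bA$ be an action and $\pi$ a factor representation of $A$, with central cover $z\in A^{**}$. Put $M=zA^{**}$ and $M(Z)=zA(Z)^{**}z$, a normal $M$-bimodule. We call $\pi$ \textit{outer} if $M(Z)$ has no non-zero $M$-central vector for any $Z\in I\setminus\{\one\}$. For a group this means that no non-trivial element extends to an inner automorphism of $M$. We call $\pi$ \textit{tracial} if $M$ is semifinite and some non-zero positive element of $\pi(A)$ has finite trace.

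\begin{Def}
The action $\bA$ is \textit{strongly outer} if every tracial factor representation of $A$ is outer, and every primitive ideal is the kernel of some outer semifinite factor representation.
\end{Def}

If $A$ is simple and has a non-zero densely defined lower semicontinuous trace, then the first condition implies the second. If $A$ is simple and monotracial, the definition just says that the GNS representation of the trace is outer, as in \cite{Na1}.

We first reduce averaging problems to factor representations. Let $B$ be a separable C$^*$-algebra. Consider finitely many pairs $(\eta_k,b_k)$, where either $\eta_k,b_k\in B$, or $\eta_k$ lies in a $B$-$B$-correspondence and $b_k=0$. Put $\delta(f)=\sum_k|f[\eta_k]-b_k|^2$. Call a factor representation with central cover $z$ \textit{good} for these pairs if $f[\eta_k]\to zb_k$ $\sigma$-weakly for all $k$, along some net of admissible families in $zB^{**}$.

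\begin{lem}\label{lem:local}
Let $f$ range over the admissible families in $B$. \ \\
(i) If $\omega$ is a normal state of a good factor representation, then $\inf\omega(\delta(f))=0$. \ \\
(ii) If all factor representations are good, then $\inf\|\delta(f)\|=0$.
\end{lem}
\begin{proof}
The maps $f[\,\cdot\,]$ form a convex set, since we can join the families $\sqrt t f$ and $\sqrt{1-t}f'$. By Goldstine's theorem and convexity, the admissible $N$-tuples in $B$ are $\sigma$-strongly dense in those in $B^{**}$. So, for any state $\omega$, allowing families in $B^{**}$ does not change $\inf\omega(\delta(f))$. Now (i) follows, because a convex set has the same $\sigma$-weak and $\sigma$-strong closures.

(ii) Let $\omega$ be a state with central decomposition $\int\omega'd\mu(\omega')$ into factor states, and let $\eps>0$. By (i) and separability, there are admissible families $f^{(n)}$ in $B$ and a Borel partition $(\Omega_n)$ of a conull set such that $\omega'(\delta(f^{(n)}))<\eps$ on $\Omega_n$. Let $z_n\in B^{**}$ be the corresponding central projections. The family $f=(z_nf_i^{(n)})_{n\le N,\,i}$ is admissible, and
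$$\delta(f)\le\sum_{n\le N}z_n\delta(f^{(n)})+\Big(1-\sum_{n\le N}z_n\Big)\sum_k|b_k|^2.$$
Hence $\inf\omega(\delta(f))=0$ for every state. The self-adjoint elements of $B$ which dominate some $\delta(f)$ form a convex set, by convexity of $|\cdot|^2$. If it missed a ball around $0$, the Hahn-Banach theorem would give a state that is bounded away from $0$ on it.
\end{proof}

\begin{lem}\label{lem:semifinite}
Let $A$ be nuclear. An outer semifinite factor representation is good for any finitely many pairs $(\eta,E(\eta))$ with $\eta\in A(Z)$, $Z\in I$.
\end{lem}
\begin{proof}
Suppose that $M=N\bar\ot N'$, where $N$ is a type I factor with matrix units $e_{ab}$. If $Z\ne\one$ and $\eta_0\in M(Z)$ is $N'$-central, then each $\sum_ce_{ca}\eta_0e_{bc}$ is $M$-central. These vectors vanish, and so $\eta_0=0$. In particular, $M(Z)=0$ if $M$ is of type I, and then $f=(z)$ works.

Otherwise, by Connes' theorem \cite{Co}, $M$ is the tensor product of a type I factor and the tracial infinite tensor product of copies of $M_2$. Write $M=N_k\bar\ot N_k'$, where $N_k'$ is generated by the copies after the $k$-th. Let $f^{k,l}$ consist of the tensor products of Pauli matrices (including $1$) in the copies $k+1,\dots,k+l$, each multiplied by $2^{-l}$. This family is admissible, and $f^{k,l}[\eta]$ commutes with these copies. Thus every $\sigma$-weak cluster point as $l\to\infty$ is $N_k'$-central. It vanishes if $Z\ne\one$. If $Z=\one$, it is the canonical conditional expectation of $z\eta$ onto $N_k$, which tends to $z\eta$ as $k\to\infty$.
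\end{proof}

The infinite part is handled by excision of pure states, as in the proofs of property (SI) used in \cite{Na1} and \cite{Na2}.

\begin{lem}\label{lem:infinite}
Let $A$ be separable and nuclear, $A_0$ a closed ideal of $A$, and $M$ a $\sigma$-finite factor. Let $\pi,\chi:A\to M$ be homomorphisms such that $\chi(A_0)=0$ and the support of $\pi(a)$ is infinite for every $a\in A_+\setminus A_0$. \ \\
(i) There is a net of finite families $(v_j)$ in $M$ such that
$$\sum v_j^*v_j\le1,\qquad\Big\|\sum v_jv_j^*\Big\|\to0,\qquad\Big\|\sum v_j^*\pi(a)v_j-\chi(a)\Big\|\to0\quad(a\in A).$$
(ii) Suppose in addition that $\bA$ is an action, $\pi=\chi$ is a factor representation generating $M$, and $A_0$ is the kernel of an outer semifinite factor representation $\sigma$. Then we can also arrange that $\|\sum v_j^*\eta v_j\|\to0$ for all $Z\in I\setminus\{\one\}$ and $\eta\in A(Z)$.
\end{lem}
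\begin{proof}
We may ignore the condition $\sum v_j^*v_j\le1$. It can be restored at the end by replacing $v_j$ with $\pi(u)v_j$, for $u$ in an approximate unit, and rescaling slightly. Fix finitely many $a$ and, in case (ii), finitely many $\eta$.

Since $A/A_0$ is nuclear, $\chi$ approximately factors through matrix algebras. Completely positive maps $A/A_0\to M_n$ correspond to positive functionals on $M_n(A/A_0)$, and these are limits of sums of pure ones. Hence $\chi$ is approximated in norm, on the given elements, by a finite sum of maps
$$a\mapsto\sum_{k,l}\rho(d_k^*ad_l)c_k^*c_l,$$
where $\rho$ is a pure state of $A/A_0$, $d_k\in A$ and $c_k\in M$. It suffices to treat one such map.

Let $0<\eps<1$. By \cite[Proposition 2.2]{AAP}, there is a positive contraction $e\in A$ such that $\rho(e)=1$ and $\|e(y-\rho(y))e\|<\eps$ for all the elements $y=d_k^*ad_l$. Adjoin a new unit to $A$. In case (i), put $g=(1)$ and $\Delta=1-e$, so that $\rho(\Delta)=0$. In case (ii), put
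$$\Delta=(1-e)+|g[e]-e|^2+\sum_{\eta,k,l}|g[d_k^*\eta d_l]|^2.$$
Since $\|\sigma(e)\|=1$, Lemmas \ref{lem:semifinite} and \ref{lem:local}(i) let us choose the admissible family $g$ in $A$ so that some normal state of $\sigma$ is less than $\eps$ at $\Delta$.

In both cases $(\eps-\Delta)_+\in A\setminus A_0$. So there are isometries $w_1,w_2,\dots\in M$ with mutually orthogonal ranges and $w_m^*\pi(\Delta)w_m\le\eps$. The columns $G_m=(\pi(g_i)w_m)_i$ are contractions with $\|1-G_m^*\pi(e)G_m\|\le2\sqrt\eps$, and hence $\|(1-\pi(e))G_m\|^2\le2\sqrt\eps$. For small $\eps$, therefore, $G_m^*\pi(y)G_m$ is close to $\rho(y)$. In case (ii), $G_m^*d_k^*\eta d_lG_m$ is also close to $0$. Thus the family
$$v_{i,m}=K^{-1/2}\sum_k\pi(d_kg_i)w_mc_k\qquad(1\le m\le K)$$
gives the required approximations for every $K$. Since $\sum_mw_mw_m^*\le1$, we have $\|\sum v_{i,m}v_{i,m}^*\|=O(1/K)$.
\end{proof}

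\begin{thm}\label{thm:mean}
A strongly outer action on a nuclear C$^*$-algebra has the mean Rohlin property.
\end{thm}
\begin{proof}
By Lemma \ref{lem:local}, it suffices to show that every factor representation $\pi$ is good for the pairs $(\eta,E(\eta))$. If $\pi$ is tracial, this is Lemma \ref{lem:semifinite}. Otherwise every non-zero positive element of $\pi(A)$ has infinite support. The ideal $\ker\pi$ is prime, hence primitive, so Lemma \ref{lem:infinite}(ii) applies with $A_0=\ker\pi$. The self-adjoint family $f$ consisting of all $(v_j+v_j^*)/\sqrt2$ and $i(v_j-v_j^*)/\sqrt2$ satisfies
$$f[\eta]=\sum v_j^*\eta v_j+\sum v_j\eta v_j^*,$$
and the second sum tends to $0$ in norm. A slight rescaling makes $f$ admissible.
\end{proof}

The same tools convert equality on traces into approximate equivariance. The von Neumann algebraic part of the next proof is close to \cite{CGNN}. A related uniqueness theorem is proved in \cite{OA} by other methods.

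\begin{pro}\label{pro:traces}
Let $A$ be separable and nuclear, and let $B$ be separable and exact. If homomorphisms $\varphi,\psi:A\to B$ satisfy $\tau\circ\varphi=\tau\circ\psi$ for all $\tau\in T(B)$, then $\varphi\ot\id_\W\sim\psi\ot\id_\W$.
\end{pro}
\begin{proof}
Fix a factor representation of $B$ generating $M$, and regard $\varphi$ and $\psi$ as maps into $M$. Let $\Tr$ be the trace of $M$; in type III it is infinite on all non-zero positive elements. Put $\nu=\Tr\circ\varphi=\Tr\circ\psi$, and let $A_0$ be the closure of the ideal of definition of $\nu$. Let $N$ and $N'$ be the weak closures of $\varphi(A_0)$ and $\psi(A_0)$, with units $P$ and $P'$. Both are the von Neumann algebra of the trace $\nu|_{A_0}$. So there is a trace-preserving isomorphism $\kappa:N\to N'$ with $\kappa(\varphi(a)P)=\psi(a)P'$ for $a\in A$.

Let $r\in N$ be a projection of finite trace. By \cite{Co}, finitely many given elements $r\varphi(a)r$ are close in $2$-norm to a unital finite-dimensional subalgebra of $rNr$. Since $M$ is a factor, $\kappa$ is implemented on this subalgebra by a partial isometry $x$ with $x^*x=r$ and $xx^*=\kappa(r)$. Letting $r$ increase to $P$, we obtain a net with
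$$x\varphi(a)x^*\to\psi(a)P',\qquad x^*\psi(a)x\to\varphi(a)P\qquad\sigma\text{-weakly}.$$
Apply Lemma \ref{lem:infinite}(i) to $(\pi,\chi)=(\psi,\varphi(\cdot)(1-P))$ and to $(\varphi,\psi(\cdot)(1-P'))$. We get families $(v_j)$ and $(v_j')$, and may assume that $v_jP=0$ and $v_j'P'=0$. Let $y$ run through $x$, the $v_j$ and the $v_j'^*$. After a slight rescaling, the matrices $\left(\begin{smallmatrix}0&y^*\\y&0\end{smallmatrix}\right)$ form an admissible family. This shows that every factor representation of $M_2(B)$ is good for the pairs
$$(c,c')=(\varphi(a)\oplus\psi(b),\ \varphi(b)\oplus\psi(a))\qquad(a,b\in A).$$

By Lemma \ref{lem:local}, there are admissible families $f^{(n)}$ in $M_2(B)$ with $f^{(n)}[c]\to c'$ for all these pairs. Put $L_j=(\sum_if_i^{(n)}\ot\ell_{ij})_n$. Then $L_j^*cL_k=\delta_{jk}c'$, and $cL_j=L_jc'$ as in Lemma \ref{lem:L}. So the $L_j$ define isometries as in the last part of Theorem \ref{thm:comparison}.
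\end{proof}

\begin{thm}\label{thm:main}
Let $\cC$ be amenable, and let $\bA$ and $\bB$ be strongly outer actions on nuclear C$^*$-algebras. Let $\theta:A\to B$ be an isomorphism with $(X\cdot\tau)\circ\theta=X\cdot(\tau\circ\theta)$ for all $X\in I$ and $\tau\in T(B)$. Then there is a cocycle conjugacy $\bA\ot\W\to\bB\ot\W$ whose restriction to $A\ot\W$ is approximately unitarily equivalent to $\theta\ot\id_\W$.
\end{thm}
\begin{proof}
By Proposition \ref{pro:traces}, $\theta\ot\id_\W$ is approximately equivariant. Apply Theorems \ref{thm:mean} and \ref{thm:exact}, and merge the copies of $\W$.
\end{proof}

\begin{cor}\label{cor:main}
Let $\cC$ be amenable, and let $\bA$ and $\bB$ be strongly outer actions on nuclear C$^*$-algebras. \ \\
(i) If $A$ and $B$ are simple and monotracial, then $\bA\ot\W$ and $\bB\ot\W$ are cocycle conjugate if and only if each $X\in I$ scales the two traces by the same factor. \ \\
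(ii) In general, $\bA\ot\W\ot\K$ and $\bB\ot\W\ot\K$ are cocycle conjugate if and only if there is an isomorphism of topological cones $T(B)\to T(A)$ commuting with each $X\in I$.
\end{cor}
\begin{proof}
The map $\tau\mapsto\tau\ot\tau_\W\ot\Tr$ identifies $T(A)$ with $T(A\ot\W\ot\K)$ equivariantly, so the conditions are necessary. The proof of Theorem \ref{thm:main} uses strong outerness only through the mean Rohlin property, which passes to tensor products. So we only need a suitable isomorphism of the algebras. In (i) we have $A\ot\W\cong\W\cong B\ot\W$. In (ii) we use that every isomorphism of topological cones $T(B)\to T(A)$ is induced by an isomorphism $A\ot\W\ot\K\to B\ot\W\ot\K$. For simple algebras this follows from \cite{EGLN}, \cite{CE} and \cite{KP}. In general it is the main theorem of \cite{OA}.
\end{proof}

Let $B\subset A$ be an inclusion of simple separable nuclear monotracial C$^*$-algebras with a trace-preserving conditional expectation of finite index. The $B$-$B$-correspondence $Q=A$ generates a rigid C$^*$-tensor category $\cC$, which acts on $B$ (see \cite{I2}). The \textit{standard invariant} consists of $\cC$, the object $Q$, and its multiplication and unit. We call the inclusion strongly outer if the action of $\cC$ is. By Frobenius reciprocity, this means that the subfactor $N\subset M$ obtained from the trace has the same standard invariant.

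\begin{cor}\label{cor:inclusion}
Let $B_1\subset A_1$ and $B_2\subset A_2$ be strongly outer inclusions as above, with extremal (for example, irreducible) subfactors. If their standard invariants are isomorphic and $\cC$ is amenable, then there is an isomorphism $A_1\ot\W\to A_2\ot\W$ mapping $B_1\ot\W$ onto $B_2\ot\W$.
\end{cor}
\begin{proof}
An object $X$ scales the trace by the right dimension of the corresponding $N$-bimodule, which is $d(X)$ by extremality. So Corollary \ref{cor:main}(i) gives a cocycle conjugacy between the two actions. Its component at $Q$ is a bijection $A_1\ot\W\to A_2\ot\W$ extending an isomorphism of the subalgebras. It preserves products by naturality. It also preserves the inner products, and hence adjoints.
\end{proof}

\section{Rohlin type theorem}\label{sec:rohlin}

Let $G$ be a coamenable compact quantum group of Kac type with $C(G)$ separable. Then $C(G)$ is nuclear, the Haar state $h$ is a faithful trace, and $\cC=\mathrm{Rep}(G)$ is amenable with $d(U)=\dim H_U$ (see \cite{NT}). Following \cite{BSV}, an action $\alpha:A\to C(G)\ot A$ has the (spatial) \textit{Rohlin property} if there is an equivariant homomorphism $\Psi:(C(G)\ot A,\Delta\ot\id)\to A_\infty$ such that $\Psi\circ\alpha$ is the inclusion of $A$. For a finite group this is the definition in \cite{Na1}.

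The spectral subspaces
$$A(U)=\{\xi\in H_U\ot A:(\id\ot\alpha)(\xi)=U_{12}\xi_{13}\}$$
form a $\cC$-algebra $\bA^\alpha$ over the fixed point algebra $A^\alpha$. By \cite{Ne}, it determines the dense $*$-subalgebra $\bigoplus_{U\in I}\bar H_U\ot A(U)$ of $A$ together with the action. The norm is determined by the faithful expectation onto $A^\alpha$. Thus morphisms between such $\cC$-algebras correspond to equivariant homomorphisms, and isomorphisms correspond to conjugacies.

Let $A$ be simple, separable, nuclear and monotracial, with tracial state $\tau$. Then $(h\ot\tau)\circ\alpha$ is a tracial state, so $\tau$ is invariant and $\alpha$ extends to $M=\pi_\tau(A)''$. Put $N=\pi_\tau(A^\alpha)''$. The action is \textit{strongly minimal} if $N'\cap M=\mathbb C$ and $A(U)\ne0$ for all $U\in I$.

\begin{lem}\label{lem:spectral}
Let $\alpha$ be strongly minimal. \ \\
(i) If $A^\alpha$ is simple and monotracial, then $\bA^\alpha$ is a strongly outer action of $\cC$, and $U\cdot\tau=d(U)\tau$ for $U\in I$. \ \\
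(ii) If $G$ is finite, then $A^\alpha$ is simple and monotracial.
\end{lem}
\begin{proof}
We use \cite[Theorem 3.3]{I2}: if an inclusion has a conditional expectation of finite index and one of the two algebras is simple, then the other is a finite direct sum of simple algebras.

Suppose that $A^\alpha$ is simple, and let $U\in I$. Put
$$P_U=\{x\in B(H_U)\ot A:(\id\ot\alpha)(x)=U_{12}x_{13}U_{12}^*\}.$$
Since $G$ is of Kac type, $\mathrm{tr}\ot\id$ is a conditional expectation of finite index from $P_U$ onto $A^\alpha$. The support in $B(H_U)\ot M$ of a non-zero ideal of $P_U$ commutes with $1\ot N$. Hence it lies in $B(H_U)\ot1$ and commutes with $U$, so it equals $1$. Thus $P_U$ is simple, and it is the closed span of $A(U)A(U)^*$. In particular, every $\mu\in A(UV)$ is a limit of sums $\sum\xi_k(\eta_k^*\mu)$ with $\xi_k,\eta_k\in A(U)$, and $\eta_k^*\mu\in A(V)$. So $\bA^\alpha$ is an action.

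(i) The trace induced by $\tau$ on $K(A(U))=P_U$ is $\Tr\ot\tau$, whence $U\cdot\tau=d(U)\tau$. An $N$-central vector in the weak closure of $A(U)$ lies in $H_U\ot1$ and is invariant. So it vanishes for $U\ne\one$.

(ii) The expectation $A\to A^\alpha$ has finite index and $N$ is a factor, so $A^\alpha$ is simple. As an $A^\alpha$-correspondence, $A$ is a finite direct sum of spaces $A(U)$. By Lemma \ref{lem:basic}, $A^\alpha$ acts on it by compact operators, and hence so does $A=A\cdot A^\alpha$. A densely defined lower semicontinuous trace $\sigma$ on $A^\alpha$ therefore induces such a trace on $A$, which must be $c\tau$ for some $c$. Since $A(\one)$ is one of the summands, $\sigma\le c\tau$. As $N$ is a factor, $\sigma$ is a multiple of $\tau$.
\end{proof}

\begin{thm}\label{thm:rohlin}
Consider strongly minimal actions $\alpha$ of $G$ on simple separable nuclear monotracial C$^*$-algebras $A$. \ \\
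(i) $\alpha\ot\id_\W$ has the Rohlin property if and only if $A^\alpha$ is simple and monotracial. This always holds if $G$ is finite. \ \\
(ii) If $\alpha$ and $\beta$ satisfy the conditions in (i), then $\alpha\ot\id_\W$ and $\beta\ot\id_\W$ are conjugate. \ \\
(iii) There is an action satisfying the conditions in (i).
\end{thm}
\begin{proof}
(i) Let $A^\alpha$ be simple and monotracial. Put $A_k=A\ot\W^{\ot k}$ and $\alpha_k=\alpha\ot\id$. For $k\ge1$, both $A_k$ and $A_k^{\alpha_k}$ are isomorphic to $\W$. The action $\bA^\alpha$ has the mean Rohlin property by Lemma \ref{lem:spectral} and Theorem \ref{thm:mean}.

The spectral subspaces of $(C(G)\ot A_1,\Delta\ot\id)$ are the correspondences $H_U\ot A_1$. They form an action of $\cC$ on $A_1$ in which $U$ scales the trace by $d(U)$. Hence any isomorphism $A_1\to A_1^{\alpha_1}$ is approximately equivariant. Theorem \ref{thm:exist} gives an equivariant homomorphism $\psi:C(G)\ot A_2\to A_2$ whose restriction to $1\ot A_2$ preserves the trace.

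The restriction of $\psi\circ\alpha_2$ to $A_2^{\alpha_2}$ is a trace-preserving endomorphism, so it is equivalent to the identity. By Theorem \ref{thm:unique} and Lemma \ref{lem:unitary}, there are unitaries $u_n\in(A_3^{\alpha_3})^\sim$ such that $\mathrm{Ad}(u_n)\circ(\psi\ot\id_\W)\circ\alpha_3\to\id$ pointwise. The map $\Psi=(\mathrm{Ad}(u_n)\circ(\psi\ot\id_\W))_n$ shows that $\alpha_3$ has the Rohlin property, and $\alpha_3$ is conjugate to $\alpha_1$.

Conversely, let $\Psi$ be a Rohlin map for $\alpha_1$, and put $B=A^\alpha\ot\W$. Then $\kappa(a)=\Psi(1\ot a)$ defines a homomorphism $A_1\to B_\infty$ which is the identity on $B$. Since $A_1$ is simple, it follows that $B$ is simple. A densely defined $\sigma\in T(B)$ extends to a lower semicontinuous trace on $B_\infty$ by the formula $\sup_{\eps>0}\lim_{n\to\omega}\sigma((x_n-\eps)_+)$, where $\omega$ is a free ultrafilter. Its composition with $\kappa$ is densely defined on $A_1$ by simplicity, so it is a multiple of the tracial state. Thus $B$ is monotracial, and $A^\alpha$ is simple and monotracial. The last assertion is Lemma \ref{lem:spectral}(ii).

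(ii) This follows from Lemma \ref{lem:spectral}(i) and Corollary \ref{cor:main}(i).

(iii) We adapt the construction for $\cO_2$ in \cite{BSV}. The algebra $B=C(G)\ot\W$ is nuclear and $KK$-contractible. By \cite[Theorem A]{Sc}, a separable exact C$^*$-algebra satisfying the UCT, with a faithful amenable tracial state, has a trace-preserving embedding into a simple unital monotracial AF algebra. Applying this to $B$ and tensoring with $\W$, we get a homomorphism $j:B\to\W$ with $\tau_\W\circ j=h\ot\tau_\W$. The endomorphism $\mu=(\id\ot j)\circ(\Delta\ot\id)$ of $B$ is equivariant for $\Delta\ot\id$, and
\begin{equation}\label{eq:mu}
(\rho\ot\tau_\W)\circ\mu=\rho(1)\,h\ot\tau_\W\qquad(\rho\in C(G)^*).
\end{equation}

Let $A=\varinjlim(B,\mu)$ with the limit action $\alpha$. By \eqref{eq:mu}, $\mu$ maps non-zero positive elements to full elements, and it pulls every densely defined trace back to a multiple of $h\ot\tau_\W$. So $A$ is simple and monotracial. The same holds for $A^\alpha=\varinjlim(1\ot\W)$, and all $A(U)$ are non-zero. Let $E_n$ be the trace-preserving expectation of $M$ onto the weak closure of the $n$-th copy of $B$. If $x\in N'\cap M$, then $E_{n+1}(x)$ commutes with $1\ot\W$, so it lies in $L^\infty(G)\ot1$. By \eqref{eq:mu}, $E_n(x)=E_n(E_{n+1}(x))$ is a scalar. Hence $x$ is a scalar.
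\end{proof}

For ordinary finite groups we can drop simplicity and all assumptions on traces, and weaken nuclearity to exactness.

\begin{cor}\label{cor:finite}
Let $\alpha$ be an action of a finite group $G$ on a separable exact C$^*$-algebra $A$, and put $A(g)=Au_g$. Then $\alpha\ot\id_\W$ has the Rohlin property if and only if $\bA$ has the mean Rohlin property. In particular, this holds if $A$ is nuclear and $\bA$ is strongly outer.
\end{cor}
\begin{proof}
Assume the mean Rohlin property. As in \cite{Na1}, we use the regular representation $\lambda$. The morphisms $au_g\mapsto au_g\ot1$ and $au_g\mapsto au_g\ot\lambda_g$ agree on $A$. Theorem \ref{thm:unique} gives $x\in(A\ot M_{|G|}\ot\W)_\infty$ commuting with $A\ot1\ot\W$. Modulo the annihilator of this algebra, $x$ is unitary and $(\alpha_g\ot\id)(x)=\lambda_g^*x$. If $e_g$ are the diagonal matrix units, then the $x^*e_gx$ form an equivariant partition of unity. Choose isomorphisms $\kappa_n:M_{|G|}\ot\W\to\W$ with $\kappa_n(1\ot w)\to w$. Applying $(\id\ot\kappa_n)_n$, we obtain Rohlin projections for $\alpha\ot\id_\W$.

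Conversely, Rohlin projections show that $\bA\ot\W$ has the mean Rohlin property. Take a corresponding admissible family $f$ in the algebraic tensor product, and a positive contraction $w\in\W$. Write $(1\ot w)f_i(1\ot w)=\sum_kf'_{ik}\ot w_k$, where the $f'_{ik}$ and $w_k$ are self-adjoint and $\tau_\W(w_kw_l)=\delta_{kl}$. Then $f'$ is admissible, and
$$f'[\eta]=(\id\ot\tau_\W)\big((1\ot w)f[\eta\ot w^2](1\ot w)\big)\to\tau_\W(w^4)E(\eta).$$
Since $\tau_\W(w^4)$ can be arbitrarily close to $1$, $\bA$ has the mean Rohlin property. The last assertion follows from Theorem \ref{thm:mean}.
\end{proof}

\begin{rem}
(1) For infinite $G$, the condition on $A^\alpha$ in Theorem \ref{thm:rohlin} is not automatic. The gauge action of $\mathbb T$ on $M_{2^\infty}$ is strongly minimal, but its fixed point algebra is not simple. \ \\
(2) Theorem \ref{thm:rohlin}(iii) provides strongly outer actions on $\W$ of categories with infinitely many non-invertible simple objects, such as $\mathrm{Rep}(SU(n))$. We have not determined whether every amenable category has a strongly outer action on $\W$, and we do not classify actions which are not strongly outer.
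\end{rem}

\end{document}
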